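\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\begin{document}

\title[Random permutation matrices and multiplicative chaos]{The characteristic polynomial of a random permutation matrix and multiplicative chaos - The fluctuations of the maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the logarithm of the maximum modulus, on the unit circle, of the characteristic polynomial of a uniform or Ewens distributed $N\times N$ permutation matrix, up to an error $o(\log\log N)$. Its fluctuations are Gaussian and of order $\sqrt{\log N}$. They are followed by a $\log\log N$ term whose coefficient is strictly larger than Bramson's. The main tool is that normalized positive powers of the modulus converge to a Poissonian multiplicative chaos measure, which is non-trivial exactly below a critical power.
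\end{abstract}

\maketitle

\section{Introduction}

The logarithm of the characteristic polynomial of a large random matrix is a basic example of a log-correlated field, and its maximum has been studied intensively since the conjectures of Fyodorov, Hiary, and Keating \cite{fhk}. For an $N\times N$ Haar unitary matrix, the maximum of the log-modulus on the unit circle is $\log N-\frac34\log\log N$ up to a tight error \cite{abb,pz,cmn}. The second term is Bramson's correction \cite{bramson}: the universal constant $\frac32$, divided by the critical exponent $2$. This paper treats the same question for random permutation matrices, where the answer has a different form.

For permutation matrices, a central limit theorem at a fixed, suitably irrational point of the circle was proved in \cite{hkos} and extended to several points in \cite{dz}. Inside the unit disc, the polynomial converges to the exponential of a power series with Poisson coefficients, see \cite{clz}. The closest result to ours is due to Cook and Zeitouni \cite{cz}, who proved that for a uniform permutation the maximum of the log-modulus is asymptotic to $x_0\log N$, with $x_0\approx0.652$. To our knowledge, no lower order term has been established. Cook and Gu have announced in lectures finer results for a related class of random trigonometric polynomials with Poissonian tails. The insight that such fields should be compared with a branching random walk in a time-dependent random environment is theirs. The maximum of that branching random walk was found by Mallein and Mi\l o\'s \cite{mm2}.

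A second way to describe the large values of a log-correlated field is Kahane's multiplicative chaos \cite{kahane}. Webb \cite{webb} proved that small powers of the characteristic polynomial of a Haar unitary matrix converge to Gaussian multiplicative chaos, and this was extended to the subcritical phase in \cite{nsw}. Webb's idea is to keep only the low frequencies of the logarithm, whose limit is explicit, and to control the rest by a variance estimate built from one- and two-point functions.

We use this idea with short cycles in the role of low frequencies. It gives a chaos limit for permutation matrices in the whole subcritical phase, provided that one normalizes by a random quantity depending on the number of cycles. The chaos measure then supplies the starting points for a second variance estimate, which locates the maximum up to $o(\log\log N)$. In particular we obtain the limit law of the maximum, and we show that Bramson's constant is replaced by a strictly larger one.

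Several other ingredients are borrowed. Truncating a second moment beyond the $L^2$-phase follows \cite{berestycki}. Chaos measures were used to bound maxima from below in \cite{cflw}. Barriers adapted to the target height are standard for branching random walks \cite{as,mm2}, and the exponent in our correction term comes from \cite{mm1}. What is particular to permutations is the arithmetic: the field is atypical near rational points, and its values at $t$ and $s$ are correlated whenever a small integer combination of $t$ and $s$ is close to an integer.

Section \ref{sec:model} introduces the model, states the results and describes the strategy. Sections \ref{sec:chaos} and \ref{sec:max} treat the chaos measure and the maximum for independent Poisson cycle counts, and Section \ref{sec:proof} returns to permutations. We close with some open problems and an appendix on random walks below a random wall.

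\section{Random Permutation Matrices, the Main Results, and the Strategy of the Proof}\label{sec:model}

Fix $\theta>0$; all constants may depend on it. Let $\pi_N$ be a random permutation of $\{1,\dots,N\}$, chosen with probability proportional to $\theta^{K_N}$, where $K_N$ is the number of cycles. The case $\theta=1$ is the uniform one. The numbers $C_\ell$ of cycles of length $\ell$ obey the Ewens formula
\begin{equation}\label{eq:ewens}
\Pp(C_\ell=a_\ell,\ \ell\le N)=\frac{N!}{\theta(\theta+1)\cdots(\theta+N-1)}\prod_{\ell\le N}\frac{(\theta/\ell)^{a_\ell}}{a_\ell!}
\end{equation}
whenever $\sum\ell a_\ell=N$. Write $\T=\R/\Z$, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. If $A_N$ is the matrix of $\pi_N$, its characteristic polynomial on the unit circle is
\[
p_N(t)=\det(I-e(t)A_N)=\prod_{\ell\le N}(1-e(\ell t))^{C_\ell}.
\]

\begin{definition}
For $\gamma>0$, let
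\[
\lambda(\gamma)=\log\int_\T|1-e(u)|^\gamma du=\log\frac{\Gamma(1+\gamma)}{\Gamma(1+\frac\gamma2)^2},\qquad f_\gamma(u)=e^{-\lambda(\gamma)}|1-e(u)|^\gamma .
\]
The function $H(\gamma)=\gamma\lambda'(\gamma)-\lambda(\gamma)=\int f_\gamma\log f_\gamma$ increases strictly from $0$ to $\infty$. Let $\gamma_*$ be the solution of $H(\gamma_*)=1/\theta$. Finally, let
\[
M_N=\max_{t\in\T}\log|p_N(t)|,\qquad \mu_{N,\gamma}(dt)=e^{-\lambda(\gamma)K_N}|p_N(t)|^\gamma dt .
\]
\end{definition}

In this notation, the theorem of \cite{cz} says that $M_N/\log N\to\lambda'(\gamma_*)$ in probability when $\theta=1$. We will not use it. We do use the following two results. The first is the Feller coupling \cite{abt}.

\begin{theorem}[Arratia, Barbour, and Tavar\'e]\label{th:abt}
The permutations $\pi_N$ can be coupled with one sequence of independent Poisson variables $Z_\ell$ of mean $\theta/\ell$ so that, for $1\le y\le N$,
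\[
\E\sum_{\ell\le N}|C_\ell-Z_\ell|\le C,\qquad \Pp(C_\ell\ne Z_\ell\text{ for some }\ell\le y)\le\frac{Cy}{N}.
\]
\end{theorem}

The second, from \cite{mm1}, concerns a Brownian motion staying below a frozen Brownian path.

\begin{theorem}[Mallein and Mi\l o\'s]\label{th:mm}
Let $B$ and $W$ be independent Brownian motions started from $0$, with positive variances $\sigma_B^2$ and $\sigma_W^2$ per unit time. There is a number $\rho=\rho(\sigma_W/\sigma_B)>\frac12$ such that for each $x>0$, almost surely as $T\to\infty$,
\[
\Pp(B\le W+x\text{ on }[0,T]\mid W)=T^{-\rho+o(1)}.
\]
The same holds if one also requires $\sqrt T<W(T)-B(T)<2\sqrt T$.
\end{theorem}

We set
\begin{equation}\label{eq:kappa}
\kappa=\frac12+2\rho\bigg(\frac{1}{\theta\gamma_*\sqrt{\lambda''(\gamma_*)}}\bigg)>\frac32 .
\end{equation}
We write $O_\Pp(1)$ for a tight sequence and $o_\Pp(1)$ for one tending to zero in probability. Our main results are the following.

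\begin{theorem}\label{th:max}
For every $\theta>0$, as $N\to\infty$,
\[
M_N=\frac{1}{\gamma_*}\Big(\log N+\lambda(\gamma_*)K_N-\kappa\log\log N\Big)+o_\Pp(\log\log N).
\]
In particular,
\[
\frac{M_N-\theta\lambda'(\gamma_*)\log N}{\sqrt{\log N}}\stackrel{d}{\to}\mathcal N\Big(0,\frac{\theta\lambda(\gamma_*)^2}{\gamma_*^2}\Big).
\]
\end{theorem}

\begin{theorem}\label{th:chaos}
For all $\theta,\gamma>0$, the measure $\mu_{N,\gamma}$ converges in distribution, in the topology of weak convergence, to the almost sure limit
\[
\mu_\gamma(dt)=\lim_{b\to\infty}\prod_{\ell<2^b}f_\gamma(\ell t)^{Z_\ell}\,dt .
\]
If $\gamma<\gamma_*$, then almost surely $\mu_\gamma$ has full support and no atoms. If $\gamma\ge\gamma_*$, then $\mu_\gamma=0$ almost surely.
\end{theorem}

\begin{remark}
For uniform permutations, $\gamma_*\approx11.75$ and $\lambda'(\gamma_*)\approx0.652$, and the limiting Gaussian has standard deviation about $0.567$. The random normalization in Theorem \ref{th:chaos} is necessary: $\lambda(\gamma)>0$ and $K_N$ fluctuates on the scale $\sqrt{\log N}$, so for $\gamma<\gamma_*$ no deterministic normalization gives a non-trivial limit.
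\end{remark}

\noindent\textbf{Strategy of proof:} We replace $C_\ell$ by $Z_\ell$ and condition on the dyadic block in which each cycle length lies. We call this information the environment. Given the environment, the lengths are independent. A length $\ell$ of size $L$ then makes $(\ell t,\ell s)$ nearly uniform on $\T^2$ once $L$ exceeds a scale $R(t,s)$, and the pairs with $R(t,s)>y$ have measure $O(1/y)$. This replaces the Toeplitz determinant asymptotics in \cite{webb}. Rational points are harmless, because finitely many cycles already make the polynomial vanish there to high order. A truncated variance estimate then gives Theorem \ref{th:chaos}.

For the maximum, consider the logarithm of the density at $\gamma_*$ formed by the first $j$ cycles. Under the natural change of measure it is close to a random walk in $j$. It must stay below the logarithm of the $j$th cycle length, which is itself a random walk and is frozen by the environment. The probability that it does so and ends close to this wall is $(\log N)^{-\kappa+o(1)}$. A first moment gives the upper bound. For the lower bound, we start from the thick points of a slightly subcritical chaos measure and estimate a conditional variance.

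\section{Variance estimates and the chaos measure of the Poisson model}\label{sec:chaos}

Let $\tau_\ell=\sum_{i\le\ell}1/i$. We may suppose that $Z_\ell$ counts the points in $(\tau_{\ell-1},\tau_\ell]$ of a Poisson process $x_1<x_2<\cdots$ of rate $\theta$. Form a list $\ell_1,\ell_2,\dots$ containing each $\ell$ exactly $Z_\ell$ times. We run through the blocks $[2^b,2^{b+1})$ in increasing order and use a uniformly random order inside each block. Define
\[
P_k(t)=\prod_{j\le k}(1-e(\ell_jt)),\qquad \Pi_k(t)=\prod_{j\le k}f_\gamma(\ell_jt),\qquad\nu_{k,\gamma}(dt)=\Pi_k(t)dt.
\]
We drop $\gamma$ from the notation when it is fixed. We write $|\nu|$ for the total mass of a measure and $|E|$ for the Lebesgue measure of a set. This section is devoted to the following statement.

\begin{proposition}\label{prop:chaos}
For each $\gamma>0$, almost surely $\nu_{k,\gamma}$ converges weakly to a finite measure $\mu_\gamma$. Almost surely, this measure has full support and no atoms if $\gamma<\gamma_*$, and is zero if $\gamma\ge\gamma_*$.
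\end{proposition}

We will repeatedly use a consequence of Bernstein's inequality $\|P'\|_\infty\le2\pi D\|P\|_\infty$. If $P$ is a polynomial in $e(t)$ of degree at most $D\ge1$, then
\begin{equation}\label{eq:bern}
|P|\ge\tfrac12\|P\|_\infty\text{ on an arc of length }\frac1{2\pi D},\qquad\|P\|_\infty^\gamma\le2^{\gamma+1}\pi D\int_\T|P|^\gamma .
\end{equation}

\subsection{The environment and equidistribution}

Let $L_j$ be the power of two with $L_j\le\ell_j<2L_j$. Put $\cE=\sigma(L_1,L_2,\dots)$, $\cF_i=\sigma(\cE,\ell_1,\dots,\ell_i)$ and $\E_i=\E(\cdot\mid\cF_i)$. We write $C_\omega$ for finite random constants that are measurable with respect to the current conditioning.

Given $\cE$, the $\ell_j$ are independent, and $\ell_j$ has weights proportional to $1/\ell$ on $[L_j,2L_j)$. These weights decrease and are at most $2/L_j$, so summation by parts gives
\begin{equation}\label{eq:fourier}
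|\E(e(\ell_jx)\mid\cE)|\le\min\Big(1,\frac1{L_j\|x\|}\Big).
\end{equation}
We have $\log L_j=x_j+O(1)$, and the number of points in a block is Poisson with bounded mean. Thus, almost surely,
\begin{equation}\label{eq:env}
\log L_j=j/\theta+o(j),\qquad\#\{j:L_j=2^b\}=o(\log b).
\end{equation}
Summing geometric series, we deduce that for $y\ge1$ and fixed $\beta>0$,
\begin{gather}
\sum_j\min(1,y/L_j)\le2\theta\log y+C_\omega,\label{eq:env1}\\
\sum_{j:\,L_j>y}(y/L_j)^\beta=o(\log\log y)\quad(y\to\infty),\label{eq:env2}\\
D_k:=\deg P_k=o(L_k\log k)\quad(k\to\infty).\label{eq:env3}
\end{gather}

The scales beyond which one or two points behave generically are
\begin{align*}
r(t)&=\sup_{q\in\Z\setminus\{0\}}\frac1{(1+|q|)^2\|qt\|},\\
R(t,s)&=\sup_{(q,q')\in\Z^2\setminus\{0\}}\frac1{(1+|q|)^2(1+|q'|)^2\|qt+q's\|}.
\end{align*}

\begin{lemma}\label{le:equi}
(i) The sets $\{r>y\}\subset\T$ and $\{R>y\}\subset\T^2$ have measure at most $C/y$. So does $\{s:R(t,s)>y\}$, if $y\ge r(t)$.

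(ii) Let $0<a<1$, and let $F$ be a function on $\T^2$ whose supremum norm and $a$-H\"older constant are at most $1$. Then
\[
\Big|\E(F(\ell_jt,\ell_js)\mid\cE)-\int_{\T^2}F\Big|\le C_a\big(R(t,s)/L_j\big)^{a/7}.
\]
The same holds for functions of one variable, with $r(t)$ in place of $R(t,s)$.
\end{lemma}

\begin{proof}
Part (i) is a union bound, since non-zero integer linear forms push Lebesgue measure to Lebesgue measure. In the last assertion, the terms with $q'=0$ are at most $r(t)\le y$.

For (ii) we may assume $R\le L_j$. The Fej\'er mean of $F$ of order $n$ is within $C_an^{-a}$ of $F$. It has $O(n^2)$ non-constant terms, and by \eqref{eq:fourier} each has expectation at most $(1+n)^4R/L_j$ in modulus. Take $n=\lceil(L_j/R)^{1/7}\rceil$. The case of one variable is identical.
\end{proof}

\subsection{First moments and rational points}

The Fourier coefficients of $f_\gamma$ are given by a classical beta integral:
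\begin{equation}\label{eq:coef}
\widehat f_\gamma(q)=\prod_{i=1}^{|q|}\frac{i-1-\gamma/2}{i+\gamma/2}.
\end{equation}
Hence $|\widehat f_\gamma(q)|\le\gamma/(\gamma+2)$ for $q\ne0$, and $\widehat f_\gamma(q)=O(|q|^{-1-\gamma})$ locally uniformly in $\gamma>0$.

\begin{lemma}\label{le:dom}
Fix a compact interval $I\subset(0,\infty)$ and $p\in[2,\infty)$. There are increasing events $\Omega_i\in\cF_i$, whose union has probability one, with the following property. On $\Omega_i$ there is an $\cF_i$-measurable $\Psi\in L^p(\T)$ such that
\[
\E_i\prod_{j\le k}f_{\gamma_j}(\ell_jt)\le\Psi(t)
\]
for almost every $t$, all $k\ge i$ and all $\gamma_1,\dots,\gamma_k\in I$.
\end{lemma}

\begin{proof}
Let $a_q=\sup_{\gamma\in I}|\widehat f_\gamma(q)|$, a summable sequence, and let $\bar f_j(t)=\E(f_{\gamma_j}(\ell_jt)\mid\cE)$. By \eqref{eq:fourier},
\begin{equation}\label{eq:fbar}
|\bar f_j(t)-1|\le\sum_{q\ne0}a_q\min\Big(1,\frac1{L_j\|qt\|}\Big).
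\end{equation}
Together with \eqref{eq:env1}, this gives
\[
\prod_{i<j\le k}\bar f_j(t)\le C_\omega\prod_{q\ne0}\|qt\|^{-2\theta a_q}.
\]
Choose $n$ so that $\xi=2\theta p\sum_{|q|>n}a_q<1$. By the weighted arithmetic-geometric mean inequality, the $p$th power of the product over $|q|>n$ has integral at most $\int_\T\|t\|^{-\xi}dt<\infty$.

Put $Q=n!$ and $\xi'=2\theta\sum_{q\ne0}a_q$. Since $\|Qt\|\le Q\|qt\|$ for $0<|q|\le n$, the product over these $q$ is at most $C\|Qt\|^{-\xi'}$. On the other hand, if $Q$ divides $\ell$, then $f_\gamma(\ell t)\le C(\ell)\|Qt\|^{\min I}$ for $\gamma\in I$. Let $\Omega_i$ be the event that at least $\xi'/\min I$ of $\ell_1,\dots,\ell_i$ are multiples of $Q$. On $\Omega_i$ the first $i$ factors cancel the singularity $\|Qt\|^{-\xi'}$. Almost surely the list contains infinitely many multiples of $Q$, because $\sum_{Q\mid\ell}1/\ell=\infty$.
\end{proof}

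Whenever we use $\E_i$ together with $\Psi$, we work on $\Omega_i$ for suitable $I$ and $p$, and let $i\to\infty$ at the end.

\subsection{The truncated variance}

\begin{lemma}\label{le:var}
Let $\gamma<\gamma_*$. There are $\alpha\in(0,1)$ and $\varepsilon>0$ such that the measures
\[
\nu_k^\Lambda(dt)=\Pi_k(t)\mathbf 1\{\Pi_j(t)\le\Lambda L_j^\alpha\text{ for }i\le j\le k\}dt
\]
satisfy, on $\Omega_i$ and for all $k\ge i$ and $\Lambda\ge1$,
\[
\E_i(|\nu_k|-|\nu_k^\Lambda|)\le C_\omega\Lambda^{-\varepsilon},\qquad\E_i(\nu_k^\Lambda\otimes\nu_k^\Lambda)\le\Lambda G(t,s)\,dt\,ds .
\]
Here $G\in L^1(\T^2)$ is $\cF_i$-measurable and does not depend on $k$ or $\Lambda$.
\end{lemma}

\begin{proof}
Let $c_\varepsilon=\lambda((1+\varepsilon)\gamma)-(1+\varepsilon)\lambda(\gamma)$, so that $f_\gamma^{1+\varepsilon}=e^{c_\varepsilon}f_{(1+\varepsilon)\gamma}$. As $\varepsilon\to0$, we have $\theta c_\varepsilon/\varepsilon\to\theta H(\gamma)<1$. Fix $\varepsilon$ and $\theta c_\varepsilon/\varepsilon<\alpha<\alpha'<1$. By Lemma \ref{le:dom},
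\[
\E_i\big(\Pi_k(t)\mathbf 1\{\Pi_j(t)>\Lambda L_j^\alpha\}\big)\le\Lambda^{-\varepsilon}L_j^{-\alpha\varepsilon}e^{c_\varepsilon j}\Psi(t).
\]
This is summable in $j$ by \eqref{eq:env}, which proves the first bound.

For the second, let $R'=\max(R(t,s),L_i)$, and let $j_0\ge i$ be the last index $j\le k$ with $L_j\le R'$. Bound $\Pi_{j_0}(t)$ by $\Lambda (R')^\alpha$, and then drop the indicators. By independence, Lemma \ref{le:equi}(ii) and \eqref{eq:env2}, the density of $\E_i(\nu_k^\Lambda\otimes\nu_k^\Lambda)$ at $(t,s)$ is at most
\[
\Lambda(R')^\alpha\,\E_i\Pi_{j_0}(s)\prod_{j_0<j\le k}\big(1+C(R'/L_j)^\beta\big)\le C_\omega\Lambda(R')^{\alpha'}\Psi(s)
\]
for some $\beta>0$. By Lemma \ref{le:equi}(i), $(R')^{\alpha'}\in L^{p'}(\T^2)$ for some $p'\in(1,2]$. Take the conjugate exponent as $p$ in Lemma \ref{le:dom}, and apply H\"older's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:chaos}}

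\emph{Convergence.} For continuous $g$,
\[
\Delta_k:=\E_k\nu_{k+1}(g)-\nu_k(g)=\int g\,\Pi_k(\bar f_{k+1}-1)\,dt .
\]
By \eqref{eq:fbar}, $\|\bar f_j-1\|_2\le CL_j^{-1/2}$. So Lemma \ref{le:dom} and Cauchy--Schwarz give $\sum_{k\ge i}\E_i|\Delta_k|<\infty$. Given $\cF_i$, the sequence $\nu_k(g)$ is therefore an $L^1$-bounded martingale plus the partial sums of an absolutely convergent series, and it converges almost surely. A countable dense set of $g$ yields the weak limit $\mu_\gamma$. Fatou's lemma gives $\E_i\mu_\gamma(O)\le\int_O\Psi$ for open $O$. Hence $\mu_\gamma$ almost surely gives no mass to the rationals.

\emph{The case $\gamma<\gamma_*$.} By Lemma \ref{le:var}, the masses $|\nu_k|$ are uniformly integrable given $\cF_i$. By dominated convergence,
\[
\E_i\mu_\gamma(g)=\int g\,\Pi_i\prod_{j>i}\bar f_j\,dt.
\]
For almost every $t$, all the factors are positive and $\sum_j|\bar f_j(t)-1|<\infty$. Thus $\Pp(\mu_\gamma(O)>0)>0$ for every open arc $O$.

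Now delete from the list all $\ell_j<2^b$. The proof of convergence applies unchanged to the remaining list. It gives a limit $\mu^{(b)}$ that is a function of $(Z_\ell)_{\ell\ge2^b}$ and gives no mass to the rationals. The measure $\mu_\gamma$ equals $\mu^{(b)}$ times a continuous function whose zeros are rational. So $\{\mu_\gamma(O)>0\}$ agrees almost surely with a tail event, and has probability one. This proves full support.

Suppose that $\mu_\gamma$ has an atom of mass greater than $\eta$, and let $\delta>0$. For all large $k$, either $|\nu_k|-|\nu_k^\Lambda|\ge\eta/2$, or $\nu_k^\Lambda\otimes\nu_k^\Lambda$ gives mass at least $\eta^2/4$ to $\{\|t-s\|\le\delta\}$. By Lemma \ref{le:var}, the conditional probability of such an atom is at most
\[
2C_\omega\eta^{-1}\Lambda^{-\varepsilon}+4\eta^{-2}\Lambda\int_{\|t-s\|\le\delta}G.
\]
Let $\delta\to0$ and then $\Lambda\to\infty$.

\emph{The case $\gamma\ge\gamma_*$.} Put $\phi(\gamma)=(1/\theta+\lambda(\gamma))/\gamma$. Its derivative is $(H(\gamma)-1/\theta)/\gamma^2$, so its unique minimum is at $\gamma_*$. Let $w_k=\log L_k-k/\theta$. For $\gamma'<\gamma$, use $\int|P_k|^\gamma\le\|P_k\|_\infty^{\gamma-\gamma'}\int|P_k|^{\gamma'}$, then \eqref{eq:bern} and $D_k\le2kL_k$. This gives
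\[
\frac{\log|\nu_{k,\gamma}|}{\gamma}\le\frac{\log|\nu_{k,\gamma'}|}{\gamma'}+k\big(\phi(\gamma')-\phi(\gamma)\big)+\Big(\frac1{\gamma'}-\frac1\gamma\Big)\big(w_k+\log(Ck)\big).
\]
If $\gamma>\gamma_*$, take $\gamma'=\gamma_*$; the right side tends to $-\infty$.

If $\gamma=\gamma_*$, take $\gamma'=\gamma_*-k^{-1/2}$. The masses $|\nu_{k,\gamma'}|$ are conditionally tight by Lemma \ref{le:dom}, and the second term is bounded. By the law of the iterated logarithm, $w_k/\sqrt k\to-\infty$ along an $\cE$-measurable subsequence. Along it $|\nu_{k,\gamma_*}|\to0$ in probability, so the almost sure limit is zero. \qed

\section{Barrier estimates and the maximum in the Poisson model}\label{sec:max}

In this section $f=f_{\gamma_*}$, and
\[
S_j(t)=\sum_{i\le j}\log f(\ell_it)=\gamma_*\log|P_j(t)|-\lambda(\gamma_*)j,\qquad k=\#\{j:L_j\le N\}.
\]
The index $k$ is $\cE$-measurable and Poisson with mean $\theta\log N+O(1)$. It tends to infinity almost surely as $N\to\infty$, and $\log L_k=\log N+O_\Pp(1)$. We will prove:

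\begin{proposition}\label{prop:max}
As $N\to\infty$, $\max_tS_k(t)=\log L_k-(\kappa+o_\Pp(1))\log k$.
\end{proposition}

\subsection{Comparison with a random walk}

Let $Y=(Y_j)$ be independent copies of $\log f(U)$, where $U$ has density $f$, taken independent of everything else. They have mean $H(\gamma_*)=1/\theta$, variance $\gamma_*^2\lambda''(\gamma_*)$, and a finite moment generating function near $0$. Given a starting index $k_1$ and a sequence $y=(y_i)$, put
\[
V_j(y)=\sum_{k_1<i\le j}y_i-\log(L_j/L_{k_1}).
\]
We apply this to $Y$ and to $y(t)=(\log f(\ell_it))_i$. The next lemma is deduced from Theorem \ref{th:mm} in the appendix.

\begin{lemma}\label{le:walk}
There is a constant $C_1$ for which the following holds. Let $k_1$, $k_2$ and $h$ be functions of $k$ with $1\le k_1\le(\log k)^3$, $0\le k-k_2\le(\log k)^3$ and $C_1\log k\le h\le(\log k)^5$.

(i) $\Pp\big(V_j(Y)\le h\text{ for }k_1\le j\le k_2,\ V_{k_2}(Y)\ge-h\mid\cE\big)=k^{-\kappa+o_\Pp(1)}$.

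(ii) Let $m=\lfloor(\log k)^{3/2}\rfloor$ and $k_2=k-m$. Then $\log(L_k/L_{k_2})=O_\Pp(m)$. For fixed $A$, uniformly in $|v|\le2A\log k$,
\[
\Pp\Big(\max_{k_2\le j\le k}\Big|V_j(Y)-V_{k_2}(Y)-\frac{j-k_2}mv\Big|\le(\log k)^{0.9}\ \Big|\ \cE\Big)\ge k^{-o_\Pp(1)}.
\]
\end{lemma}

These estimates transfer to the field through its one- and two-point functions.

\begin{lemma}\label{le:comp}
There is a constant $C_2$ such that, with $R_0=L_{k_1}k^{-C_2}$, the following holds. Let $k_1\le k'\le k$. Let $\psi$ be an $\cE$-measurable function of $(y_i)_{k_1<i\le k'}$ with values in $[0,1]$ that is $1$-Lipschitz in each variable. Put
\[
\Phi(t)=\psi(y(t))\prod_{k_1<i\le k'}f(\ell_it),\qquad p=\E(\psi(Y)\mid\cE),
\]
where $\Phi(t)=0$ if a factor vanishes. Then
\begin{align*}
\E_{k_1}\Phi(t)&=p+O(k^{-2\kappa-1})&&\text{if }r(t)\le R_0,\\
\E_{k_1}\Phi(t)\Phi(s)&=p^2+O(k^{-2\kappa-1})&&\text{if }R(t,s)\le R_0.
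\end{align*}
\end{lemma}

\begin{proof}
If all $\ell_it$ and $\ell_is$ are replaced by independent uniform variables, the expectations become $p$ and $p^2$. We make this replacement for one $i$ at a time. Let $a=\min(\gamma_*,\frac12)$ and $C_2=7(2\kappa+2)/a$.

The function $f$ is $a$-H\"older, and $x\mapsto x\psi(\dots,\log x,\dots)$ is $2$-Lipschitz on $[0,\infty)$. So, as a function of the $i$th variable or pair, the integrand is the product of the other factors $f$ times a function of bounded H\"older norm. By Lemma \ref{le:equi}(ii), one replacement costs $O(k^{-2\kappa-2})$ times the expectation of the other factors. By the same lemma, that expectation is at most $(1+O(k^{-2\kappa-2}))^k=O(1)$. There are at most $k$ replacements.
\end{proof}

For a closed set $E$ defined by bounds on the $V_j$, we use the cutoff $\psi_E(y)=\max(0,1-\operatorname{dist}(y,E))$, with distance in the $\ell^1$ norm. It equals $1$ on $E$, and it vanishes unless the bounds defining $E$ hold up to an error $1$.

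\subsection{The upper bound}

By Proposition \ref{prop:chaos}, $\sup_j|\nu_{j,\gamma_*}|<\infty$ almost surely. So \eqref{eq:bern} and $D_j\le2jL_j$ show that, almost surely for large $N$,
\begin{equation}\label{eq:barrier}
S_j(t)\le\log L_j+2\log k\qquad\text{for all }j\le k\text{ and }t\in\T.
\end{equation}
Let $\mathcal G$ be the set of $t$ at which these inequalities hold and $S_k(t)\ge\log L_k-\kappa\log k$. We claim that
\begin{equation}\label{eq:first}
\nu_{k,\gamma_*}(\mathcal G)\le k^{-\kappa+o_\Pp(1)}.
\end{equation}

Take $k_1=\lceil(\log k)^2\rceil$, so that $R_0$ grows faster than any power of $k$. We split $\mathcal G$ into three parts.

First consider the points with $r(t)>R_0$. By Lemmas \ref{le:equi}(i) and \ref{le:dom}, their mass has $\E_i$-expectation at most $C\|\Psi\|_2R_0^{-1/2}$.

Next consider the points with $r(t)\le R_0$ and $S_{k_1}(t)\le-(\log k)^3$. By Lemma \ref{le:comp} with $\psi=1$, their mass has $\E_{k_1}$-expectation at most $2e^{-(\log k)^3}$.

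At the remaining points of $\mathcal G$,
\[
-2(\log k)^3\le S_{k_1}(t)-\log L_{k_1}\le2\log k
\]
for large $N$. With $h=(\log k)^4$, it follows that $V_j(y(t))\le h$ for $k_1\le j\le k$ and $V_k(y(t))\ge-h$. Apply Lemma \ref{le:comp} to the cutoff of this event, and then Lemma \ref{le:walk}(i) with $k_2=k$. The $\E_{k_1}$-expectation of the remaining mass is at most $|\nu_{k_1,\gamma_*}|k^{-\kappa+o_\Pp(1)}$. Markov's inequality now gives \eqref{eq:first}.

Suppose that $\max S_k\ge\log L_k-c\log k$ for a fixed $c<\kappa$. By \eqref{eq:bern} and \eqref{eq:barrier}, for large $N$ the set $\mathcal G$ contains an arc of length $1/(2\pi D_k)$ on which $e^{S_k}\ge2^{-\gamma_*}L_kk^{-c}$. By \eqref{eq:env3}, this arc has mass at least $k^{-c-o(1)}$. By \eqref{eq:first}, the probability of this tends to zero.

\subsection{Thick points of the chaos measure}

The lower bound starts from the following consequence of Proposition \ref{prop:chaos}.

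\begin{lemma}\label{le:thick}
For each $\delta\in(0,1)$ there is $d\in(0,1)$ such that, almost surely for large $n$, the set
\[
T_n=\{t:r(t)\le L_n^{1/2},\ S_n(t)\ge\log L_n-dn\}
\]
satisfies $|T_n|\ge e^{(1-\delta)dn}/L_n$.
\end{lemma}

\begin{proof}
Choose $\gamma\in((1-\delta/2)\gamma_*,\gamma_*)$ so that $d_0=\gamma_*(\lambda'(\gamma_*)-\lambda'(\gamma))<\frac12$. Then
\[
d_1:=\frac1\theta-H(\gamma)=\int_\gamma^{\gamma_*}u\lambda''(u)du\ge(1-\delta/2)d_0.
\]
Let $\eta>0$. For small $\xi>0$, the $\nu_{n,\gamma}$-mass of $\{|\log|P_n|-\lambda'(\gamma)n|>\eta n\}$ is at most
\[
\sum_\pm|\nu_{n,\gamma\pm\xi}|\exp\Big(n\big(\lambda(\gamma\pm\xi)-\lambda(\gamma)\mp\xi\lambda'(\gamma)-\xi\eta\big)\Big),
\]
which tends to zero. The mass of $\{r>L_n^{1/2}\}$ has $\E_i$-expectation at most $C\|\Psi\|_2L_n^{-1/4}$. This is summable, so that mass also tends to zero almost surely.

Since $|\nu_{n,\gamma}|$ has a positive limit, the complement $T'_n$ of these two sets has mass bounded away from zero. On $T_n'$ the density of $\nu_{n,\gamma}$ is at most $e^{n(H(\gamma)+\gamma\eta)}$. Hence
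\[
|T_n'|\ge e^{n(d_1-\gamma\eta-o(1))}/L_n.
\]
Moreover $\lambda(\gamma_*)+1/\theta=\gamma_*\lambda'(\gamma_*)$, so on $T_n'$ we have $S_n\ge\log L_n-n(d_0+\gamma_*\eta+o(1))$. Take $d=d_0+2\gamma_*\eta$, with $\eta$ so small that $d<1$ and $d_1-\gamma\eta>(1-\delta)d$.
\end{proof}

\subsection{The lower bound and proof of Proposition \ref{prop:max}}

Fix $\varepsilon\in(0,1)$ and a constant
\[
A>2\max(C_1,\ \theta C_2,\ C_2+2\kappa+2).
\]
Apply Lemma \ref{le:thick} with $\delta=\varepsilon/A$. Put $k_1=\lceil(A/d)\log k\rceil$ and $T=T_{k_1}$, an $\cF_{k_1}$-measurable set. Almost surely for large $N$, we have $R_0\ge L_{k_1}^{1/2}$, and for $t\in T$,
\begin{equation}\label{eq:seed}
|T|L_{k_1}\ge k^{A-\varepsilon},\qquad r(t)\le R_0,\qquad S_{k_1}(t)\ge\log L_{k_1}-A\log k-1.
\end{equation}

Let $m$ and $k_2$ be as in Lemma \ref{le:walk}(ii), and put
\[
h=\tfrac A2\log k,\qquad u=(A-\kappa-2\varepsilon)\log k\ge h.
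\]
Let $E$ be the set of sequences satisfying
\begin{gather}
V_j\le h\quad(k_1\le j\le k_2),\qquad V_{k_2}\ge-h,\label{eq:mid}\\
V_j\le u+(\log k)^{0.9}\quad(k_2\le j\le k),\qquad V_k\ge u-(\log k)^{0.9}.\label{eq:late}
\end{gather}
Given \eqref{eq:mid}, the conditions \eqref{eq:late} hold if the path stays within $(\log k)^{0.9}$ of the straight line from $V_{k_2}$ to $u$. So Lemma \ref{le:walk} gives
\[
p:=\E(\psi_E(Y)\mid\cE)\ge k^{-\kappa-o_\Pp(1)}.
\]
Define $\Phi$ as in Lemma \ref{le:comp}, with $\psi=\psi_E$ and $k'=k$, and let $X=\int_T\Phi(t)dt$. Then $\E_{k_1}X=(1+o_\Pp(1))p|T|$. We will show that
\begin{equation}\label{eq:second}
\E_{k_1}X^2\le(1+o_\Pp(1))p^2|T|^2 .
\end{equation}

By Lemma \ref{le:comp}, the pairs $(t,s)\in T^2$ with $R=R(t,s)\le R_0$ contribute at most $(1+o_\Pp(1))p^2|T|^2$.

For a pair with $R>R_0$, let $j$ be the last index in $[k_1,k]$ with $L_j\le R$, and let $j=k_1$ if there is none. The barrier at time $j$ gives
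\[
\Phi(t)\le\frac{L_j}{L_{k_1}}e^{b_j}\prod_{j<i\le k}f(\ell_it),\qquad b_j=\begin{cases}h+1,&j<k_2,\\u+(\log k)^{0.9}+1,&j\ge k_2.\end{cases}
\]
The product over $j<i\le k$ is empty unless $R<L_k$. By Lemma \ref{le:equi}(ii) and \eqref{eq:env2}, uniformly over all these pairs,
\[
\prod_{j<i\le k}\E\big(f(\ell_it)f(\ell_is)\mid\cE\big)\le k^{o(1)}.
\]
It remains to treat the factors of $\Phi(s)$ with index at most $j$, and to integrate over $s$. Since $r(t)\le R_0$, Lemma \ref{le:equi}(i) gives $|\{s:R(t,s)>y\}|\le C/y$ for $y\ge R_0$.

\emph{Pairs with $j<k_2$.} Bound $\psi_E(y(s))$ by $1$. The factors $f(\ell_is)$ with $k_1<i\le j$ have a product of expectation at most $2$, by Lemma \ref{le:comp}. Here $R_0<R<L_k$ and $L_j\le k^{C_2}R$. So the integral of $L_j$ over such $s$ is at most $Ck^{C_2}\log L_k$. These pairs contribute at most
\[
\frac{|T|}{L_{k_1}}\,k^{A/2+C_2+1+o(1)}.
\]

\emph{Pairs with $j\ge k_2$.} Let $E'$ be defined by \eqref{eq:mid} with $h+1$ in place of $h$. Then $\psi_E\le\psi_{E'}$, and $\psi_{E'}$ involves only indices up to $k_2\le j$. By Lemmas \ref{le:comp} and \ref{le:walk}(i),
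\[
\E_{k_1}\Big(\psi_{E'}(y(s))\prod_{k_1<i\le j}f(\ell_is)\Big)\le k^{-\kappa+o_\Pp(1)}.
\]
Here $R\ge L_{k_2}$ and $L_j\le\min(R,L_k)$. So the integral of $L_j$ over such $s$ is at most $C(1+\log(L_k/L_{k_2}))=O_\Pp(m)$. These pairs contribute at most
\[
\frac{|T|}{L_{k_1}}\,k^{A-2\kappa-2\varepsilon+o_\Pp(1)}.
\]

Divide both contributions by $p^2|T|^2$ and use \eqref{eq:seed}. The result is at most
\[
k^{-A/2+C_2+2\kappa+1+\varepsilon+o_\Pp(1)}+k^{-\varepsilon+o_\Pp(1)},
\]
which tends to zero in probability by the choice of $A$. This proves \eqref{eq:second}.

By Cauchy--Schwarz, $X>0$ with probability tending to one. In that case some $t\in T$ satisfies \eqref{eq:late} up to an error $1$. By \eqref{eq:seed},
\[
S_k(t)=S_{k_1}(t)+V_k(y(t))+\log(L_k/L_{k_1})\ge\log L_k-(\kappa+2\varepsilon+o(1))\log k.
\]
As $\varepsilon$ is arbitrary, this and the upper bound prove Proposition \ref{prop:max}. \qed

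\section{Proof of the main results}\label{sec:proof}

We use the coupling of Theorem \ref{th:abt}. Only the longest cycles remain to be dealt with.

\begin{proof}[Proof of Theorem \ref{th:max}]
Let $k$ be as in Section \ref{sec:max}. All of $\ell_1,\dots,\ell_k$ are less than $2N$, and $\sum_{N<\ell<2N}Z_\ell$ has bounded mean. So this list and the list of cycle lengths of $\pi_N$ differ in $O_\Pp(1)$ entries. With probability at least $1-C\varepsilon$, all the differing entries exceed $\varepsilon N$. Also $\E D_k\le2\theta N$.

If $P$ has degree at most $D$, the arc in \eqref{eq:bern} contains a point where $|1-e(\ell t)|\ge c\min(1,\ell/D)$. Therefore
\[
\tfrac c2\min(1,\ell/D)\|P\|_\infty\le\|(1-e(\ell\,\cdot))P\|_\infty\le2\|P\|_\infty.
\]
Start from the product over the entries common to both lists, and multiply in the remaining factors of $p_N$, or of $P_k$, one at a time. All degrees are $O_\Pp(N)$, so
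\[
M_N=\log\|P_k\|_\infty+O_\Pp(1)=\frac{\max S_k+\lambda(\gamma_*)k}{\gamma_*}+O_\Pp(1).
\]
We have $k=K_N+O_\Pp(1)$, $\log L_k=\log N+O_\Pp(1)$ and $\log k=\log\log N+O_\Pp(1)$. Proposition \ref{prop:max} now gives the expansion. The central limit theorem follows because $k$ is Poisson with mean $\theta\log N+O(1)$, and $1+\theta\lambda(\gamma_*)=\theta\gamma_*\lambda'(\gamma_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chaos}]
By Proposition \ref{prop:chaos}, it suffices to show that $\mu_{N,\gamma}(g)\to\mu_\gamma(g)$ in probability for each continuous $g$. Fix a small $\varepsilon>0$, and let $y$ be the power of two in $(\varepsilon N/2,\varepsilon N]$. Put
\[
\nu(dt)=\prod_{\ell<y}f_\gamma(\ell t)^{C_\ell}dt,\qquad\nu'(dt)=\prod_{\ell<y}f_\gamma(\ell t)^{Z_\ell}dt.
\]
Then $\Pp(\nu\ne\nu')\le C\varepsilon$, and $\nu'\to\mu_\gamma$ almost surely.

Let $c=(c_1,\dots,c_J)$ be the cycle lengths that are at least $y$, in uniformly random order. We have $J\le2/\varepsilon$. By Theorem \ref{th:abt}, $J\to\infty$ in probability as $N\to\infty$ and then $\varepsilon\to0$. Write $\nu_g(\xi)=\int g(t)e(\xi t)\nu(dt)$, and define $\nu'_g$ likewise. Expanding the long cycles in absolutely convergent Fourier series gives
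\begin{equation}\label{eq:top}
\mu_{N,\gamma}(g)-\nu(g)=\sum_{q\in\Z^J\setminus\{0\}}\nu_g(q\cdot c)\prod_{i\le J}\widehat f_\gamma(q_i).
\end{equation}
By \eqref{eq:coef}, if $J\ge1$, the vectors with all coordinates equal contribute at most $C\|g\|_\infty|\nu|(\gamma/(\gamma+2))^{J-1}$.

Now fix a value $J_0\ge2$ of $J$ and a vector $q$ whose coordinates are not all equal, say $q_1\ne q_2$. The prefactor in \eqref{eq:ewens} is $O(N^{1-\theta})$, and $e^{\theta\tau_{y-1}}=O(N^\theta)$. So for each $c^0\in\Z^{J_0}$,
\[
\Pp(C_\ell=a_\ell\text{ for }\ell<y,\ c=c^0)\le C(\varepsilon)N^{1-J_0}\,\Pp(Z_\ell=a_\ell\text{ for }\ell<y).
\]
Once the $a_\ell$ and $c_3,\dots,c_{J_0}$ are fixed, the sum $c_1+c_2$ is fixed. Then $q\cdot c$ takes each integer value at most once. With $n=N\max_i|q_i|$, we obtain
\[
\E\big(\min(1,|\nu_g(q\cdot c)|^2);J=J_0\big)\le C(\varepsilon)\,\E\,\frac1N\sum_{|\xi|\le n}\min(1,|\nu_g'(\xi)|^2).
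\]
The random variable on the right is bounded. Comparison with the Fej\'er kernel of order $2n$ shows that it is at most
\[
C(q,g)\iint\min\big(1,(N\|t-s\|)^{-2}\big)\nu'(dt)\nu'(ds).
\]
This tends to zero almost surely, since $\nu'\to\mu_\gamma$ and $\mu_\gamma$ has no atoms. Thus each such term of \eqref{eq:top} tends to zero in probability.

The terms are dominated by $\|g\|_\infty|\nu|\prod_i|\widehat f_\gamma(q_i)|$, and $J$ is bounded. So on $\{\nu=\nu'\}$ the sum over all such $q$ is $o_\Pp(1)$. Letting $N\to\infty$ and then $\varepsilon\to0$ completes the proof.
\end{proof}

\section{Discussion and open problems}

The cycle lengths enter Theorem \ref{th:max} twice. Their number produces the Gaussian fluctuations. The irregular growth of their logarithms roughens the barrier, and this is what raises $\frac32$ to $\kappa$. We know of no closed form for $\rho$, and hence none for $\kappa$.

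\subsection{The order one term}
We have not reduced the error in Theorem \ref{th:max} to $O_\Pp(1)$. We expect this to be possible only after $\kappa\log\log N$ is replaced by a quantity depending on the environment, essentially minus the logarithm of the probability in Lemma \ref{le:walk}(i) with a barrier of bounded height. Convergence in law after such a centering is open.

\subsection{The critical power}
At $\gamma=\gamma_*$ the measure $\mu_{N,\gamma}$ tends to zero. It would be interesting to know whether a further normalization, depending on the environment, gives a non-trivial critical chaos measure.

\subsection{Other sparse matrix models}
Sums of independent permutation matrices also lead to Poissonian fields \cite{clz}. Their characteristic polynomials do not factor over cycles, so the equidistribution argument used here does not apply to them.

\section*{Appendix: Random walks below a random wall}

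Let $B$ and $W$ be independent Brownian motions with variances $\gamma_*^2\lambda''(\gamma_*)$ and $\theta^{-2}$ per unit time. Their exponent $\rho$ is the one in \eqref{eq:kappa}. For a continuous function $\varphi$, put
\[
q_T(\varphi;a)=\Pp\big(B\le\varphi+a\text{ on }[0,T],\ B(T)\ge\varphi(T)-a\big),
\]
where the probability is over $B$ only. An estimate of the following type underlies \cite{mm2}; we derive the version we need.

\begin{lemma}\label{le:bm}
Fix $a,K>0$, and let $W_\eta(s)=W(s)+\eta s$. Then $q_T(W_\eta;a)=T^{-\kappa+o_\Pp(1)}$ as $T\to\infty$, uniformly in $|\eta|\le K/\sqrt T$.
\end{lemma}

\begin{proof}
By the Cameron--Martin formula,
\[
\Big|\log\frac{q_T(W_\eta;a)}{q_T(W;a)}\Big|\le C\big(|\eta|(|W(T)|+a)+\eta^2T\big)=O_\Pp(1).
\]
So we may take $\eta=0$. Put $T'=T/3$, $\widetilde B(s)=B(T-s)-B(T)$ and $\widetilde W(s)=W(T-s)-W(T)$. For each $T$, the pair $(\widetilde B,\widetilde W)$ has the law of $(B,W)$ on $[0,T]$. Thus Theorem \ref{th:mm} applies to it in probability.

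The event defining $q_T$ implies that $B\le W+a$ and $\widetilde B\le\widetilde W+2a$ on $[0,T']$, and that $|B(T)-W(T)|\le a$. The first two conditions involve the independent increments of $B$ on the first and last thirds of $[0,T]$. Given these, the third condition has probability $O(T^{-1/2})$. This proves the upper bound $T^{-2\rho-1/2+o_\Pp(1)}$.

For the lower bound, require $B\le W+a$ on $[0,T']$ and $\sqrt{T'}<W(T')-B(T')<2\sqrt{T'}$, and the same for $(\widetilde B,\widetilde W)$. This has probability $T^{-2\rho+o_\Pp(1)}$. Next require $B(T)-W(T)\in[-a,0]$. This confines $B(2T')-B(T')$ to an interval of length $a$ at distance $O_\Pp(\sqrt T)$ from zero, so it costs a factor $T^{-1/2-o_\Pp(1)}$.

Now $B\le W+a$ on the first and last thirds. On the middle third, $B$ is a bridge whose endpoints are at least $\sqrt{T'}$ below $W$. It stays below $W$ with at least the probability for endpoints exactly $\sqrt{T'}$ below $W$. That probability is almost surely positive, and by scaling its law does not depend on $T$.
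\end{proof}

We also need the Koml\'os--Major--Tusn\'ady theorem \cite{kmt}. A random walk with centered i.i.d.\ steps having a finite moment generating function near $0$ can be coupled with a Brownian motion of the same variance so that their maximal difference over the first $n$ steps exceeds $C\log n+x$ with probability at most $Ce^{-cx}$, for all $n\ge1$ and $x>0$.

\begin{proof}[Proof of Lemma \ref{le:walk}]
The quantities in the lemma depend only on $k$ and $L_1,\dots,L_k$. The index $k$ counts the points $x_j$ in an interval $(0,\tau]$, with $\tau=\log N+O(1)$ deterministic. Given $k$, these points are uniform order statistics. We may therefore write
\[
x_j=\tau x_j'/x'_{k+1}=(1+\theta\eta)x_j'\qquad(j\le k),
\]
where $(x_j')$ is a Poisson process of rate $\theta$ independent of $k$, and $\eta=O_\Pp(k^{-1/2})$. Couple $x_j'-j/\theta$ with $W$, and put $w_j=\log L_j-j/\theta$. With probability tending to one,
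\[
\max_{j\le k}|w_j-W_\eta(j)|\le C\log k.
\]

(i) Put $T=k_2-k_1$ and $\varphi(s)=W_\eta(k_1+s)-W_\eta(k_1)$. Couple the partial sums of $Y_i-1/\theta$, $i>k_1$, with $B$. If $C_1$ is large, then for a set of environments of probability tending to one,
\[
\sup_{0\le s\le T}\big|V_{k_1+\lfloor s\rfloor}(Y)-B(s)+\varphi(s)\big|\le h/2
\]
outside an event of conditional probability $k^{-\kappa-1}$. Here we used that Brownian oscillations over $k$ unit intervals exceed $\log k$ with probability smaller than any power of $k$. So the probability in (i) lies between
\[
q_T(\varphi;h/2)-k^{-\kappa-1}\quad\text{and}\quad q_T(\varphi;3h/2)+k^{-\kappa-1}.
\]
Rescale space by $h$ and time by $h^2$. The time horizon becomes $T/h^2=k^{1-o(1)}$, and the slope becomes $\eta h=O_\Pp((T/h^2)^{-1/2})$. Lemma \ref{le:bm} gives the claim.

(ii) Kolmogorov's maximal inequality for $(x_j')$ gives
\[
\max_{k_2\le j\le k}|w_j-w_{k_2}|=O_\Pp(\sqrt m).
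\]
This proves the first assertion. Put $z=(\log k)^{0.9}$. Since $\sqrt m=o(z)$, it remains to keep the centered walk within $z/2$ of the line $s\mapsto vs/m$ for $m$ steps. By the Cameron--Martin formula and symmetry,
\[
\Pp\Big(\sup_{s\le m}|B(s)-vs/m|\le z/4\Big)\ge e^{-Cv^2/m}\,\Pp\Big(\sup_{s\le m}|B(s)|\le z/4\Big).
\]
The right side is at least $\frac12e^{-CA^2\sqrt{\log k}}$ for large $k$. The coupling error over $m$ steps exceeds $z/4$ with probability at most $Ce^{-cz}$, which is much smaller.
\end{proof}

\end{document}
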